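# Asymptotic stability of ground states of the pure power and cubic–quintic Schrödinger equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic stability of ground states of the one-dimensional focusing Schrödinger equation under arbitrary small $H^1$ perturbations, with no symmetry, spectral or Fermi golden rule hypothesis. For the nonlinearity $|u|^{p-1}u$ this covers every $p\in(2,3+\sqrt3\,]$ except $p=3$, where it is false, and every larger $p<5$ outside a sequence tending to $5$. For the cubic–quintic nonlinearity it covers every frequency outside a sequence tending to infinity.

## 1. Introduction

Consider
$$iu_t+u_{xx}+f(u)=0,\qquad x\in\mathbb R,\qquad f(u)=g(|u|^2)u,$$
in the two cases
$$\text{(P)}\quad f(u)=|u|^{p-1}u,\ \ 2<p<5,\ p\neq3,\qquad\qquad \text{(CQ)}\quad f(u)=|u|^2u+|u|^4u .$$
Let $Q_\omega$ be the positive even $H^1$ solution of $Q''-\omega Q+f(Q)=0$. All these ground states are orbitally stable in $H^1$ [CL, O].

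**Definition.** $Q_{\omega_0}$ is *asymptotically stable* if, for every $u(0)$ sufficiently close to $Q_{\omega_0}$ in $H^1(\mathbb R)$, there are $\omega_+>0$, $\xi_+\in\mathbb R$ and $C^1$ functions $\vartheta,y$ such that, as $t\to+\infty$, we have $\dot y\to2\xi_+$, $\dot\vartheta\to\omega_++\xi_+^2$ and
$$e^{-i\vartheta(t)}u(t,x+y(t))\to e^{i\xi_+x}Q_{\omega_+}(x)\quad\text{uniformly on compact sets.}$$

Uniform convergence on all of $\mathbb R$ cannot hold, because a small $H^1$ perturbation may contain small solitons. For $p=3$ even local convergence fails, because of two-soliton bound states (see [M]).

In both cases the linearization at $Q_\omega$ has one internal mode, of frequency $\lambda\omega$ with $0<\lambda<1$. It can decay only through nonlinear radiation. The classical sufficient condition is the *Fermi golden rule* [Si, BP, SW]: a coefficient $\Gamma_N$ must be nonzero, where $N$ is the least integer with $N\lambda>1$. The order $N$ tends to infinity as $p\to5$ in (P) and as $\omega\to\infty$ in (CQ).

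### Previous results

The following results all concern even solutions.

- Martel [M] proved asymptotic stability for (CQ) with $\omega$ small. Rialland [R] extended this to other near-cubic equations.
- Cuccagna and Maeda [CM1] proved it for (P) with $0<|p-3|\ll1$. They indicate an extension to $\lambda>1/2$ outside an unspecified discrete set of exponents.
- Assuming $\lambda'(p)<0$, they treat $1/3<\lambda<1/2$ outside a discrete set [CM2]. They treat $1/4<\lambda<1/3$ under the further hypothesis $\Gamma_4\ne0$, which they conjecture to hold generically. They leave $N\ge5$ open because $f$ is not smooth enough.
- In [CM3] they treat $0\le2-p\ll1$, assuming numerical spectral information.

For weighted data and no internal mode, see [CG]. To my knowledge, asymptotic stability in $H^1$ was not known for any explicit pure power.

### New results

**Theorem 1.** *There is a sequence $3+\sqrt3<\pi_1<\pi_2<\dots\to5$ such that the ground states of (P) are asymptotically stable for every $p\in(2,5)\setminus\{3,\pi_1,\pi_2,\dots\}$. In particular, this holds for every $p\in(2,3+\sqrt3\,]\setminus\{3\}$, including $p=4$.*

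**Theorem 2.** *There is a sequence $0<\omega_1<\omega_2<\dots\to\infty$ such that the ground state $Q_\omega$ of (CQ) is asymptotically stable for every other $\omega>0$.*

Call a *breather* a solution $e^{i\omega t}\phi(t,x)$, with $\phi\in C(\mathbb R;H^1)$ periodic in $t$, which is not a solitary wave. The next theorem replaces the Fermi golden rule by a necessary and sufficient condition.

**Theorem 3.** *In cases (P) and (CQ), a ground state with $1/\lambda\notin\mathbb N$ is asymptotically stable if and only if some $H^1$ neighbourhood of it contains no initial datum of a breather.*

I do not decide what happens at the exceptional values, which include those with $1/\lambda\in\mathbb N$, or for $p\le2$. No decay rate is claimed.

### Method

The proof has three new ingredients.

1. We construct exact periodic solutions of the equation with a localized forcing, and show that this forcing is square integrable in time along every nearby solution (§§3–4).
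2. For (P) with $\lambda>1/2$, a small breather would vanish at a point of space-time far out in its tail. Since $f$ is not smooth at $0$, that zero would radiate (§5).
3. We continue $\Gamma_N$ analytically, beyond the range where it describes radiation, to the mass-critical limit. There it is nonzero for every $N$ (§6).

The large-scale virial estimate is due to Kowalczyk, Martel and Muñoz [KMM]. Its combination with a smoothing estimate is due to Cuccagna and Maeda [CM1], and our forced solutions are an exact version of their refined profiles [CM2]. The functional that detects radiation follows [KM, M]. Momentum conservation is used to control the velocity of kinks in [CLY], as it is here for solitons.

## 2. Linear theory

Write $\langle u,v\rangle=\operatorname{Re}\int u\bar v$, $\|\cdot\|$ for the $L^2$ norm, and $\langle x\rangle=(1+x^2)^{1/2}$. The spaces $L^2_\gamma$ and $H^k_\gamma$ carry the weight $e^{\gamma|x|}$.

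By scaling, the reference ground state $Q$ has frequency $1$.

- In (P), put $a=\frac{p-1}2$. Then $Q^{2a}=(a+1)\operatorname{sech}^2(ax)$.
- In (CQ), put $\tau=(1+\frac{16}3\omega_0)^{-1/2}\in(0,1)$. The rescaled equation has $g(s)=4\tau s+3(1-\tau^2)s^2$ and $Q^2=(\tau+\cosh2x)^{-1}$. In estimates for this case, read $p=3$ and $a=2$.

The *critical endpoint* is $a=2$ in (P) and $\tau=0$ in (CQ). The mass $M(\omega)=\|Q_\omega\|^2$ equals $M(1)\omega^{1/a-1/2}$ in (P). In (CQ) it satisfies $M'(\omega)=\tau/\big(2\sqrt\omega\,(\tau^2+(1-\tau^2)\omega)\big)$. Hence $M'>0$, and near the critical endpoint
$$|M^{(k)}(1)|\le C_kM'(1),\qquad k\ge1.\tag{2.1}$$

Let $U_2=g'(Q^2)Q^2$, $U_1=g(Q^2)+U_2$ and $L_\pm=-\partial_x^2+1-U_1\mp U_2$. The linearized equation is $i\eta_t=\mathcal L\eta:=L_+\operatorname{Re}\eta+iL_-\operatorname{Im}\eta$. Put
$$L(\mu)=-\partial_x^2+1-\mathcal U-\mu J,\qquad \mathcal U=\begin{pmatrix}U_1&U_2\\U_2&U_1\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
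Thus $L(\mu)(\alpha,\beta)=0$ means $L_\pm(\alpha\pm\beta)=\mu(\alpha\mp\beta)$. Exchanging the components changes the sign of $\mu$. Recall that $\ker L_+=\mathbb RQ'$, $\ker L_-=\mathbb RQ$ and $L_-\ge0$. A subscript $\omega$ refers to the linearization at $Q_\omega$, to which the results below apply after scaling.

**Lemma 2.1.**

1. *There is $\lambda\in(0,1)$ such that, for $\mu>0$, $L(\mu)$ has an $L^2$ kernel exactly when $\mu=\lambda$. This kernel is spanned by a real even vector $\mathbf a_1=(\alpha_1,\beta_1)$. Moreover $\int(\alpha_1^2-\beta_1^2)>0$, and $e^{\sqrt{1-\lambda}\,x}\alpha_1(x)$ has a nonzero limit at $+\infty$.*
2. *$L(1)w=0$ has no nonzero bounded solution.*
3. *As $a$ goes from $1$ to $2$ in (P), or $\tau$ from $1$ to $0$ in (CQ), $\lambda$ is analytic and decreases strictly from $1$ to $0$. In (P), $\lambda^2>1-(p-3)^2/4$ for all $p$ considered.*

For (P), much of this is in [CGNT, KS]. We give one proof for both cases.

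*Proof.* Let $S=\partial_x-Q'/Q$. We use the identity
$$S^2L_+L_-=M_+M_-S^2,\qquad M_\pm=-\partial_x^2+1-d\pm e,$$
from [CGNT, §3.4] and [M, Lemma 1]. Here $(d,e)=\big((a-1)^2,\,a(a-1)\big)\operatorname{sech}^2(ax)$ in (P), and $(d,e)=(1,2)(1-\tau^2)Q^4$ in (CQ). With $\nu=|a-1|/a<1$,
$$0<d<|e|,\qquad d\le a^2\nu^2\operatorname{sech}^2(ax),\qquad |e|\le a^2\nu\operatorname{sech}^2(ax),$$
and all these inequalities are strict in (CQ).

Given a solution $(\alpha,\beta)$ with $\mu>0$, set $W_-=S^2(\alpha-\beta)$ and $W_+=\mu^{-1}M_-W_-$. Then $Z_1=W_++W_-$ and $Z_2=\operatorname{sgn}(e)(W_--W_+)$ satisfy
$$-Z_1''+(1-\mu-d)Z_1=|e|Z_2,\qquad -Z_2''+(1+\mu-d)Z_2=|e|Z_1.\tag{2.2}$$
This map preserves boundedness and square integrability. It is injective, because $L_+L_-$ annihilates $\ker S^2=\operatorname{span}(Q,xQ)$. Conversely, a nonzero $L^2$ solution of (2.2) gives a nonzero element of $\ker L(\mu)$ through $\alpha+\beta=(S^*)^2W_+$.

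*The range $\mu\le1$.* With $s,t=(Z_1\pm Z_2)/\sqrt2$, the quadratic form of (2.2) is
$$q_\mu=\int s'^2-(d+|e|)s^2+t'^2+(|e|-d)t^2+s^2+t^2-2\mu st .$$
The operator $-\partial_x^2-a^2\nu(\nu+1)\operatorname{sech}^2(ax)$ has lowest eigenvalue $-a^2\nu^2$, with eigenfunction $\operatorname{sech}^\nu(ax)$. It is nonnegative on functions vanishing at $0$, by comparison with the case $\nu=1$, where $\tanh(ax)$ is a null solution. Hence $q_0$ is coercive, and $q_\mu$ is positive definite on $\{s(0)=0\}$ for $0\le\mu\le1$. On the other hand, $q_1<0$ at $Z=(\chi(x/R),0)$ for a cutoff $\chi$ and large $R$.

Let $\lambda\in(0,1)$ be the largest $\mu$ with $q_\mu\ge0$. Then $q_\lambda$ has a zero-energy ground state $Z^\lambda$. By Perron–Frobenius it is simple and even, with positive components. For $\mu<\lambda$ we have $q_\mu>0$.

For $\lambda<\mu\le1$ we have $q_\mu(Z^\lambda)<0$. A nonzero bounded solution $Z$ of (2.2) would make $q_\mu\le0$ on the plane spanned by $Z$ and $Z^\lambda$. This contradicts positivity on $\{s(0)=0\}$. The argument applies at $\mu=1$ because $Z'$ and $Z_2$ then decay exponentially.

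By (2.2) and positivity, $Z_1^\lambda\gtrsim e^{-\sqrt{1-\lambda}|x|}$, so the limit in part 1 cannot vanish. Also $\lambda\int(\alpha_1^2-\beta_1^2)=\langle L_-(\alpha_1-\beta_1),\alpha_1-\beta_1\rangle>0$.

*The range $\mu>1$.* A nonzero $L^2$ solution may be taken real, even or odd, and asymptotic to $(0,1)e^{-\sqrt{1+\mu}\,x}$ at $+\infty$. Consider an interval $[x_1,\infty)$, $x_1\ge0$, on which $Z_2$ is positive and decreasing. From
$$|Z_1(x)|\le\int_x^\infty (y-x)\big(d|Z_1|+|e|Z_2\big)\,dy,\qquad \int_0^\infty a^2y\operatorname{sech}^2(ay)\,dy=\ln2,$$
we get $|Z_1|\le\frac{\nu\ln2}{1-\nu^2\ln2}Z_2$ there. Therefore
$$Z_2''\ge\Big(2-a^2\nu^2\Big[1+\frac{\ln2}{1-\nu^2\ln2}\Big]\Big)Z_2>0,$$
because either $a\nu\le1$ and $\nu\le\frac12$, or $a\nu\le\frac12$ and $\nu\le1$. By continuation, $Z_2(0)>0>Z_2'(0)$. This contradicts parity.

*Part 3.* Analyticity follows from simplicity and $\int J\mathbf a_1\cdot\mathbf a_1\neq0$. In (P), after the substitution $x\mapsto x/a$, the form is a positive multiple of
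$$\int|Z'|^2+a^{-2}\big((1-\mu)Z_1^2+(1+\mu)Z_2^2\big)-\operatorname{sech}^2x\,\big(\nu^2|Z|^2+2\nu Z_1Z_2\big).$$
For positive $Z$ and $\mu<1$, this is strictly decreasing in $a\in(1,2)$. In (CQ), $d$ and $e$ are strictly decreasing in $\tau$. Testing on the ground state gives monotonicity in both cases.

At the cubic endpoint $d,e\to0$ uniformly, so $\lambda\to1$. At the critical endpoint, $s=\operatorname{sech}^{1/2}(2x)$ and $t=\epsilon s$ give $q_\mu<0$ for any $\mu>0$ and small $\epsilon>0$, so $\lambda\to0$. Finally, at $Z^\lambda$,
$$0=q_\lambda>(1-a^2\nu^2)\|s\|^2+\|t\|^2-2\lambda\|s\|\|t\|,$$
which gives $\lambda^2>1-a^2\nu^2$. ∎

Set
$$T^0=\big(iQ,\ -Q',\ ixQ,\ \partial_\omega Q,\ \alpha_1+\beta_1,\ i(\alpha_1-\beta_1)\big).$$
The real span of these six functions is invariant under $i\mathcal L$, with eigenvalues $0,\pm i\lambda$. The matrix $\langle T_j^0,iT_k^0\rangle$ is invertible, since $M'(1)$, $\|Q\|$ and $\int(\alpha_1^2-\beta_1^2)$ are nonzero. Write $\vec h=(h,\bar h)$, $\mathbf t_j=\overrightarrow{iT_j^0}$, and $(\cdot,\cdot)$ for the Hermitian product on $L^2(\mathbb R;\mathbb C^2)$.

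**Lemma 2.2.** *Let $0<\gamma<1/4$ and $\delta_0>0$. There is $C$ such that, for all $\mu\in\mathbb R$, $m\in\mathbb C^6$ and compactly supported $w\in H^2(\mathbb R;\mathbb C^2)$,*
$$\|w\|_{L^2_{-\gamma}}\le\delta_0|m|+C\Big\|L(\mu)w-\sum_j m_j\mathbf t_j\Big\|_{L^1}+C\sum_j|(w,\mathbf t_j)|.$$

*Proof.* Otherwise there is a sequence with $\|w\|_{L^2_{-\gamma}}=1$, $m$ bounded, and the last two quantities tending to zero. Each component solves $-w''+\kappa^2w=G$ with $\kappa^2=1\mp\mu$. Here $G$ is bounded in $L^1$, and has uniformly exponentially small tails up to $o(1)$. For any root with $\operatorname{Re}\kappa\ge0$,
$$w'+\kappa w=\int_x^\infty e^{\kappa(x-y)}G\,dy,\qquad w'-\kappa w=-\int_{-\infty}^xe^{-\kappa(x-y)}G\,dy.\tag{2.3}$$
So $|w'|+|\kappa||w|\lesssim1$, and the normalization forces $\mu$ to be bounded. A subsequence converges locally uniformly and in $L^2_{-\gamma}$ to some $w\neq0$ with $L(\mu)w=\sum m_j\mathbf t_j$ and $(w,\mathbf t_j)=0$. Pair this equation with $\vec T^0_k$. Since $L(\mu)\vec T_k^0\in\operatorname{span}(\mathbf t_j)$, we obtain $m=0$.

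A component with $\kappa^2>0$ is bounded, hence decays exponentially. If $\kappa^2<0$, both roots are allowed in (2.3), so the component again decays exponentially. If $\kappa=0$, (2.3) shows that it is bounded. By Lemma 2.1, $w\in\operatorname{span}(\vec T_j^0)$. The orthogonality conditions then give $w=0$, a contradiction. ∎

**Lemma 2.3.** *Restrict to real even functions.*

1. *Let $\mu>0$, $\mu\ne\lambda$ and $\sqrt{(1-\mu)_+}<\gamma<\sqrt{1+\mu}$. The kernel of $L(\mu)$ in $H^2_{-\gamma}$ is a line $\mathbb R\Psi_\mu$, independent of $\gamma$ and analytic in the parameters. Moreover $L(\mu)$ maps $H^2_\gamma$ isomorphically onto $\{F\in L^2_\gamma:\int F\cdot\Psi_\mu=0\}$.*
2. *Fix $\mu_0>1$ and $0<c<1$. For $\mu\ge\mu_0$ and $\omega$ near $1$, normalize $\Psi=\Psi_{\mu,\omega}$ by $\int|\Psi|^2\operatorname{sech}x=1$. Then*
$$|\Psi|+\mu^{-1/2}|\Psi'|\lesssim1,\qquad \mu^{1/2}|\partial_\mu\Psi|+|\partial_\omega\Psi|\lesssim\langle x\rangle,$$
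$$\|w\|_{H^1_c}+\mu^{1/2}\|w\|_{L^2_c}\lesssim\|L_\omega(\mu)w\|_{L^2_c}\qquad(w\in H^2_c).$$

*Proof.* Without the potential, the operator $H^2_\gamma\to L^2_\gamma$ is injective, with range $\{\int F_1\cosh(\sqrt{1-\mu}\,x)=0\}$. The potential is a compact perturbation, so $L(\mu)$ has index $-1$. It is injective by Lemma 2.1. Part 1 follows by duality.

For part 2, put $k=\sqrt{\mu-\omega}$ and $k'=\sqrt{\mu+\omega}$. Then
$$\Psi=C\begin{pmatrix}\cos kx\\0\end{pmatrix}+\operatorname{diag}\Big(-\frac{\sin k|x|}{2k},\ \frac{e^{-k'|x|}}{2k'}\Big)*(\mathcal U\Psi).$$
For large $\mu$ the integral operator has norm $O(\mu^{-1/2})$ on $L^\infty$. The bounds on $\Psi$ follow by a Neumann series and differentiation.

For $w\in H^2_c$, integrate the first component from $\pm\infty$ and use the decaying Green function for the second. This bounds the left side of the last inequality by $C\|L_\omega(\mu)w+\mathcal Uw\|_{L^2_c}$. The potential term is absorbed for large $\mu$. On compact sets of $\mu$, use part 1 and the same formulas. ∎

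## 3. Forced periodic solutions

Assume $1/\lambda\notin\mathbb N$ and define $N\ge2$ by $(N-1)\lambda<1<N\lambda$. Fix $\ell$ and $c$ with
$$\lambda<\ell<\frac1{N-1},\qquad 0<c<\frac{1-(N-1)\ell}2 .$$
In particular $c<1/4$. Let $\mathcal X^s=H^s(\mathbb T;H^1_c)$ and $\mathcal Y^s=H^s(\mathbb T;L^2_c)$, restricted to functions $\sum v_n(x)e^{in\theta}$ with all $v_n$ real and even. Let $V=\alpha_1e^{i\theta}+\beta_1e^{-i\theta}$ be the internal mode at $Q_\omega$, and $\lambda_\omega$ its frequency.

**Proposition 3.1.** *For $(\omega,z)$ near $(1,0)$, with $z=re^{i\theta}$, there are an even function $\phi[\omega,z]$ and real numbers $\Lambda(\omega,r)$ and $b_n(\omega,r)$, $n\ge N$, such that*
$$\phi''-\omega\phi+f(\phi)-i\Lambda\partial_\theta\phi=R:=\Xi\operatorname{sech}x,\qquad \Xi=\sum_{n\ge N}b_n\big(\Psi^1_{n\Lambda,\omega}e^{in\theta}+\Psi^2_{n\Lambda,\omega}e^{-in\theta}\big).\tag{3.1}$$
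*They have the following properties.*

1. *$w:=\phi-Q_\omega-rV$ is $O(r^2)$ in $\mathcal X^2$, $\sum n^4b_n^2\lesssim r^4$, and $\Lambda=\lambda_\omega+O(r)$.*
2. *$\phi$ is bounded in $H^3_c$. It is $C^1$ in $(\omega,z)$ with values in $H^1_c$, and $\|\nabla_{\omega,z}w\|_{H^1_c}\lesssim r$.*
3. *$\Xi$ is $C^1$, with $|\Xi|\lesssim r^2$ and $|\nabla_{\omega,z}\Xi|\lesssim r\langle x\rangle$. For $r>0$, $\Lambda$ is $C^1$ with bounded gradient. The function $B(\omega,r):=(\sum b_n^2)^{1/2}$ is continuous.*

*Proof.* First treat $\Lambda$ as a free parameter near $\lambda$. Consider the linear problem for $(w,h,b)$, with $h\in\mathbb R$:
$$(\mathcal L_\omega+i\Lambda\partial_\theta)w+h\,i\partial_\theta V+\Xi\operatorname{sech}x=F,\qquad w\perp V .$$
The operator acts as $L_{+,\omega}$ on $w_0$ and as $L_\omega(n\Lambda)$ on $(w_n,w_{-n})$. Each block is uniquely solvable.

- For $n=0$ and $2\le n<N$, the operator is invertible.
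- For $n=1$, the unknown $h$ removes the cokernel, since $\int J\mathbf a_1\cdot\mathbf a_1\ne0$.
- For $n\ge N$, Lemma 2.3 applies, with
$$b_n=\int(F_n,F_{-n})\cdot\Psi_{n\Lambda,\omega}.\tag{3.2}$$

By Lemma 2.3, the solution operator $\mathcal S_{\omega,\Lambda}:\mathcal Y^s\to\mathcal X^s\times\mathbb R\times\ell^2_s$ is uniformly bounded, where $\ell^2_s$ has weight $n^s$.

Differentiating the $n$-th block in $\Lambda$ produces the source $nJ(w_n,w_{-n})-nb_n\,\partial_\mu\Psi\operatorname{sech}x$. Its norm is $\lesssim n^{1/2}\|(F_n,F_{-n})\|_{L^2_c}$. The $\omega$-derivative is no worse. So the parameter derivatives of $\mathcal S$ lose at most half a $\theta$-derivative. They are strongly continuous, because each block is continuous.

Let $\mathcal N(v)=f(Q_\omega+v)-f(Q_\omega)-Df(Q_\omega)v$. We have $f\in C^2$ and $\mathcal X^1\subset L^\infty$. The chain rule gives $\|\mathcal N(v)\|_{\mathcal Y^2}\lesssim\|v\|_{\mathcal X^2}^2$ for small $v$. It also shows that $\mathcal N:\mathcal X^1\to\mathcal Y^1$ is $C^1$ in $(v,\omega)$, with derivatives $O(\|v\|_{\mathcal X^1})$. Hence
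$$(w,h,b)=\mathcal S_{\omega,\Lambda}\,\mathcal N(rV+w)\tag{3.3}$$
is a contraction for the $\mathcal X^1$ metric on the ball $\|w\|_{\mathcal X^2}\le Cr^2$, which is complete for that metric.

At the fixed point, $\mathcal N(rV+w)$ is bounded in $\mathcal Y^2$ and continuous in the parameters in $\mathcal Y^1$, hence in $\mathcal Y^{3/2}$. This compensates for the loss of half a derivative. Taking difference quotients in (3.3) shows that $(w,h,b)$ is $C^1$ with values in $\mathcal X^1\times\mathbb R\times\ell^2_1$. Its derivatives in $r$, $\omega$, $\Lambda$ are $O(r)$, $O(r)$, $O(r^2)$ respectively.

Equation (3.1) holds when $h=r(\Lambda-\lambda_\omega)$. The equation $\Lambda=\lambda_\omega+h/r$ is a contraction in $\Lambda$, and its solution has bounded gradient.

Since $r^{-1}\partial_\theta w=O(r)$ in $\mathcal X^1\subset C(\mathbb T;H^1_c)$, the function $\phi$ is $C^1$ also at $z=0$. The bounds on $\Xi$ follow from Lemma 2.3. Finally, $R$ and $\partial_\theta\phi$ are bounded in $H^1_c$, so (3.1) gives the $H^3_c$ bound. ∎

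If $B(\omega,r)=0$ for some small $r>0$, then $e^{i\omega t}\phi[\omega,re^{-i\Lambda t}]$ is an even breather.

## 4. The dynamics

**Proposition 4.1.** *If $B(\omega,r)>0$ for all $(\omega,r)$ near $(1,0)$ with $r>0$, then $Q$ is asymptotically stable.*

*Proof.* We will choose $A$ large, and then $\varepsilon$ small. Implicit constants are independent of $A$, $\varepsilon$ and time.

**Step 1: modulation.** Let $T=(i\phi,-\phi',ix\phi,\partial_\omega\phi,\partial_{\operatorname{Re}z}\phi,\partial_{\operatorname{Im}z}\phi)$. By orbital stability and the implicit function theorem, data close to $Q$ give
$$u(t,x+y)=e^{i\vartheta+i\xi x}\big(\phi[\omega,z]+\eta\big),\qquad \|\eta\|_{H^1}+|\omega-1|+|\xi|+|z|\le\varepsilon$$
for all $t\ge0$, with $C^1$ parameters and
$$\langle\eta,iT_1\rangle=\langle\eta,iT_2\rangle=0,\qquad\langle\eta,iT_j^0\rangle=0\quad(3\le j\le6).\tag{4.1}$$
Define $m\in\mathbb R^4\times\mathbb C=\mathbb R^6$ by
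$$m=\big(\dot\vartheta-\xi\dot y+\xi^2-\omega,\ \ \dot y-2\xi,\ \ \dot\xi,\ \ \dot\omega,\ \ \dot z+i\Lambda z\big).$$
Then
$$i\eta_t+\eta''-(\omega+m_1+m_3x)\eta-im_2\eta'+f(\eta)+H=0,\tag{4.2}$$
$$H=f(\phi+\eta)-f(\phi)-f(\eta)+i\,m\cdot T+R .$$

Let $\zeta=(\operatorname{sech}x)^{1/A}$, $\varrho=\langle x\rangle^{2/3}/\zeta$ and $h=\zeta\eta$. Put
$$X=\|h'\|,\qquad Y=\|\eta\|_{L^2_{-c/4}},\qquad Z=\|\Xi/\varrho\|,\qquad D=X+Y+Z+B .$$
Note that $\|R\|_{L^2_c}\lesssim Z$. From $|h(x)|\lesssim Y+\langle x\rangle^{1/2}X$ we get
$$\|\eta'\|_{L^2_{-c/4}}+\|\eta'\|_{L^2(|x|\le2A)}+A^{-1}\|\eta\|_{L^2(|x|\le2A)}\lesssim X+Y.\tag{4.3}$$

Differentiate (4.1) and move all $x$-derivatives onto the test functions, using the $H^3_c$ bound on $\phi$. The matrix multiplying $m$ is invertible, and $|f(\phi+\eta)-f(\phi)-f(\eta)|\lesssim|\phi||\eta|$. Therefore
$$|m|+\|H\|_{L^2_{c/2}}\lesssim Y+Z.\tag{4.4}$$

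**Step 2: conservation laws.** By (4.1) and the evenness of $\phi$, the conserved mass and momentum are
$$\|u\|^2=\|\phi\|^2+\|\eta\|^2,\qquad\langle iu,u'\rangle=\xi\|u\|^2+\langle i\eta,\eta'\rangle.$$
Equation (4.2) gives $\frac d{dt}\|\eta\|^2=-2\langle H,i\eta\rangle$ and $\frac d{dt}\langle i\eta,\eta'\rangle=-m_3\|\eta\|^2-2\langle H,\eta'\rangle$. Thus $m_3\|\phi\|^2=2\langle H,\eta'\rangle$, and
$$|\dot\xi|+\Big|\frac d{dt}\|\phi\|^2\Big|\lesssim(Y+Z)(X+Y).\tag{4.5}$$
These identities and the virial identity below are justified by mollification in the original frame. There the remainder lies in $C(H^1)$ and solves a Schrödinger equation with source in $C(L^2)$.

**Step 3: virial estimate.** Let $\Phi=\int_0^x\zeta^2$, $\mathcal A=2\Phi\partial_x+\Phi'$ and $I=\frac12\langle i\eta,\mathcal A\eta\rangle$. Then $|\Phi|\lesssim\min(|x|,A)$ and $|I|\lesssim A\varepsilon^2$. Since $(\ln\zeta)''=-A^{-1}\operatorname{sech}^2x$,
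$$\dot I=2X^2-\frac1A\int|h|^2\operatorname{sech}^2x-m_3\int\Phi|\eta|^2+m_2\langle ih',h\rangle-\langle f(\eta)+H,\mathcal A\eta\rangle.$$
By (4.3)–(4.5), the terms containing $m_3$, $m_2$ and $H$ are $\lesssim(Y+Z)(X+Y)$.

Integration by parts gives $|\langle f(\eta),\mathcal A\eta\rangle|\lesssim W:=\int e^{|x|/A}|h|^3$. As in [KMM], integrating by parts on each half-line,
$$W\lesssim A\int e^{|x|/A}|h|^2|h'|\lesssim A\|\eta\|_\infty^{1/2}W^{1/2}X.$$
So $W\lesssim A^2\varepsilon X^2$. For every $t_1>2$ we obtain
$$\int_0^{t_1}X^2\lesssim A\varepsilon^2+\int_0^{t_1}(Y^2+Z^2).\tag{4.6}$$

**Step 4: local estimate.** Let $\chi_A=\chi(x/A)$, where $\chi$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $\tilde\eta=\chi_A\eta$ satisfies
$$i\tilde\eta_t=\mathcal L\tilde\eta-i\,m\cdot T^0-R+E,\tag{4.7}$$
where
$$\begin{aligned}E={}&2\chi_A'\eta'+\chi_A''\eta+i\,m\cdot(T^0-\chi_AT)+(1-\chi_A)R\\&+\chi_A\big[(\omega-1+m_1+m_3x)\eta+im_2\eta'-f(\phi+\eta)+f(\phi)+Df(Q)\eta\big].\end{aligned}$$
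Measure these terms in the norm $\|\varrho\,\cdot\|$. By (4.3), the first two are $\lesssim A^{-1/3}(X+Y)$. Each of the others is bounded by $D$ times either $C_A\varepsilon$ or a factor exponentially small in $A$. With $\delta=A^{-1/3}+C_A\varepsilon$, and using (4.1),
$$\|\varrho E\|+\sum_j|\langle\tilde\eta,iT^0_j\rangle|+\|\eta-\tilde\eta\|_{L^2_{-c/4}}\lesssim\delta D.\tag{4.8}$$

Multiply (4.7) and its conjugate by a Lipschitz time cutoff, supported in $[0,t_1]$ and equal to $1$ on $[1,t_1-1]$. Take the Fourier transform in $t$ and apply Lemma 2.2 at each frequency. Using $\|\cdot\|_{L^1}\lesssim\|\varrho\,\cdot\|$ and Plancherel's theorem,
$$\int_0^{t_1}Y^2\lesssim\delta_0^2\int_0^{t_1}|m|^2+C(\delta_0)\Big(C_A\varepsilon^2+\int_0^{t_1}(Z^2+\delta^2D^2)\Big).$$
Fix $\delta_0$ small. By (4.4),
$$\int_0^{t_1}Y^2\lesssim C_A\varepsilon^2+\int_0^{t_1}(Z^2+\delta^2D^2).\tag{4.9}$$

**Step 5: the forcing.** By construction, $\mathcal L_\omega\Xi=-i\Lambda\partial_\theta\Xi$. Along the solution, therefore,
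$$i\tfrac d{dt}\Xi=\mathcal L_\omega\Xi+O(\varepsilon|m|\langle x\rangle).$$
Moreover $\langle iT^0_{j,\omega},\Xi\rangle=0$, because the frequencies $n\Lambda$, $n\ge N$, differ from $0$ and $\pm\lambda_\omega$. In (4.7) we may replace $\mathcal L$ and $T^0$ by $\mathcal L_\omega$ and $T^0_\omega$ without affecting the bound on $E$. Hence
$$\frac d{dt}\langle i\tilde\eta,\Xi\rangle=-\int|\Xi|^2\operatorname{sech}x+O(\delta D^2).\tag{4.10}$$

Let $G(\omega,z)$ be either $\int|\Xi|^2\operatorname{sech}x$ or $Z^2$, and let $\bar G$ be its mean in $\theta$. By Parseval, $\bar G=B^2$ in the first case and $\bar G\lesssim B^2$ in the second.

Let $K=\Lambda^{-1}\partial_\theta^{-1}(G-\bar G)$, with mean zero. Proposition 3.1 gives $|\nabla G|\le C_ArZ$ and $Z+B\lesssim r^2$. It follows that $K$ is $C^1$, with $|K|\lesssim r^4$ and $|\nabla_{\omega,z}K|\le C_Ar(Z+B)$. Consequently
$$\dot K=-(G-\bar G)+O(C_A\varepsilon D^2).$$
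So time integrals of $G$ and $\bar G$ agree up to acceptable errors. Applying this to both choices of $G$ and using (4.10),
$$\int_0^{t_1}(Z^2+B^2)\lesssim C_A\varepsilon^2+\delta\int_0^{t_1}D^2.\tag{4.11}$$

**Step 6: conclusion.** For $A$ large and then $\varepsilon$ small, (4.6), (4.9) and (4.11) give $\int_0^\infty D^2<\infty$.

The parameters $(\omega,z)$ are Lipschitz in time, $\eta$ is bounded in $H^1$, and $\eta_t$ is bounded in $H^{-1}_{\rm loc}$. So $B$ and $Y$ are uniformly continuous in time, and hence tend to zero. The hypothesis on $B$ forces $z\to0$. Also $\eta\to0$ locally uniformly, and $m\to0$ by (4.4).

By (4.5), $\xi$ and $\|\phi\|^2$ converge. Since $z\to0$ and $M'>0$, $\omega$ converges too. The limits of $\dot y$ and $\dot\vartheta$ follow from $m\to0$. ∎

**Proof of Theorem 3.** If there are no nearby breathers, then $B>0$ for small $r>0$, and Proposition 4.1 applies.

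Conversely, suppose that $e^{i\omega t}\phi(t,x)$, with $\phi$ of period $t_0$, converges as in the definition. At the times $nt_0$ it is a phase multiple of $u(0)$. Since the limit is nonzero, $y(nt_0)$ is bounded. Passing to a subsequence shows that $u(0)$ is the datum of a solitary wave. ∎

## 5. Pure powers with $\lambda>1/2$ have no small breathers

**Proposition 5.1.** *In case (P) with $\lambda>1/2$, we have $B(\omega,r)>0$ for $\omega$ near $1$ and all small $r>0$.*

*Proof.* Suppose $B=0$. After scaling and decreasing $c$, we may take $\omega=1$. With $F=f(\phi)$,
$$-\phi_n''+(1-n\Lambda)\phi_n=F_n .\tag{5.1}$$
Put $\kappa=\sqrt{1-\Lambda}$, so that $\kappa+c<1$, and put $k_n=\sqrt{n\Lambda-1}$ for $n\ge2$. Since $\phi_n$ is even and decays,
$$\int_0^\infty F_n(x)\cos(k_nx)\,dx=0\qquad(n\ge2).\tag{5.2}$$
We will contradict (5.2) for large $n$.

**Step 1: the tail.** Let $v=\phi-Q$ and $G=f(\phi)-f(Q)$, and write $[v](x)=\|v(\cdot,x)\|_{H^2(\mathbb T)}$. We know that $[v]\lesssim re^{-c|x|}$. The chain rule gives $[G]\lesssim e^{-c|x|}[v]$.

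For $x\ge0$, $v_n$ and $v_n'$ are integrals of $G_n(y)$ against kernels with the following uniform bounds:

- $Ce^{-|x-y|}$ for $n\le0$;
- $Ce^{-\kappa|x-y|}$ for $n=1$;
- $C\mathbf 1_{y>x}$ for $n\ge2$.

Finitely many iterations give $[v]\lesssim re^{-\kappa|x|}$. One more gives
$$v=C_re^{-\kappa x}e^{i\theta}+O\big(re^{-(\kappa+c)x}\big),\qquad x\ge0,\tag{5.3}$$
in $H^2(\mathbb T)$, with the same error bound for the $x$-derivative. Compare this with $v_1=r\alpha_1+O(r^2)$ at a large fixed $x$. By Lemma 2.1, $C_r/r$ tends to a nonzero limit as $r\to0$. Changing the sign of $\mathbf a_1$ if necessary, we may assume the limit is positive.

**Step 2: the zero.** We have $Q\sim C_0e^{-x}$. Define $x_r$ by $C_re^{-\kappa x_r}=C_0e^{-x_r}$, so $x_r\to\infty$ as $r\to0$. By (5.3), for small $r$ the function $\phi$ has no zero with $x\ge0$ and $|x-x_r|\ge1$. Also
$$(\phi/Q)(\theta,x_r+x)=1+e^{(1-\kappa)x+i\theta}+o(1)\quad\text{in }C^1(\mathbb T\times[-1,1]).$$
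Hence $\phi$ has exactly one zero $(\theta_0,x_0)$ in $\mathbb T\times[0,\infty)$. It has $x_0>0$, and the differential $\mathsf D:\mathbb R^2\to\mathbb C$ of $\phi$ there is invertible.

From now on $r$ is fixed, constants may depend on it, and $x\ge0$. We have
$$[\phi]\lesssim e^{-\kappa x},\qquad|\phi|\gtrsim e^{-\kappa x}\min\big(1,\ |\theta-\theta_0|+|x-x_0|\big).$$
The functions $\phi$ and $\phi_x$ are bounded in $H^2(\mathbb T)$, and $\phi_{xx}$ is bounded. So $\phi\in C^{1,1/2}$.

**Step 3: the zero determines the high harmonics.** For large $M$, put $K=M^{1-\delta}$ with $\delta=1/100$. Define
$$\phi^K=\sum_{|n|\le K}\phi_ne^{in\theta},\qquad \phi_*=\mathsf D(\theta-\theta_0,x-x_0),\qquad \mathcal T(K)^2=\sum_{|n|>K}\|\phi_n\|_\infty^2 .$$
Let $\chi_K=\chi_0\big(K(\theta-\theta_0),K(x-x_0)\big)$, where $\chi_0\in C_c^\infty(\mathbb R^2)$ equals $1$ near the origin. We have
$$|\phi-\phi^K|\lesssim K^{-3/2}e^{-\kappa x},\qquad|\partial_\theta^j\phi^K|\lesssim K^{j-1}e^{-\kappa x}\quad(j\ge1).$$
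Decompose
$$F=\chi_Kf(\phi_*)+\chi_K\big(f(\phi^K)-f(\phi_*)\big)+(1-\chi_K)f(\phi^K)+\big(f(\phi)-f(\phi^K)\big),$$
and consider harmonics $M<|n|\le2M$.

- The first term has $L^1$ norm $O(K^{-p-2})$. Call its Fourier coefficients $S_n$.
- On the support of $\chi_K$, $\phi_*=O(K^{-1})$ and $\phi^K-\phi_*=O(K^{-3/2})$. So the second term has $L^1$ norm $O(K^{-p-5/2})$.
- On the support of $1-\chi_K$, $|\phi^K|\gtrsim K^{-1}e^{-\kappa x}$, and hence $|\partial^j_\theta\phi^K|\lesssim K^j|\phi^K|$. The $j$-th $\theta$-derivative of the third term is therefore $O(K^je^{-p\kappa x})$ for every $j$. Its coefficients are smaller in $L^1_x$ than any power of $M$.
- The last term is pointwise $O(e^{-\kappa x}|\phi-\phi^K|)$.

By Minkowski's inequality and Parseval,
$$\Big(\sum_{M<|n|\le2M}\|F_n-S_n\|_{L^1}^2\Big)^{1/2}\lesssim M^{1/2}K^{-p-5/2}+\mathcal T(K).\tag{5.4}$$
Equation (5.1) gives $\|\phi_n\|_\infty\lesssim|n|^{-1/2}\|F_n\|_{L^1}$. So the harmonics $M<|n|\le2M$ contribute at most $C(K^{-p-2}+M^{-1/2}\mathcal T(K))$ to $\mathcal T(M)$.

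Summing over dyadic blocks, a bound $\mathcal T(M)\lesssim M^{-s}$ improves to the exponent
$$\min\{(1-\delta)(p+2),\ (1-\delta)s+\tfrac12\}.$$
Starting from $s=0$, finitely many steps reach $s=(1-\delta)(p+2)$. As $p<5$, the right side of (5.4) is then $O(M^{-p-2+0.14})$, which is $o(M^{-p-3/2})$.

**Step 4: the zero radiates.** View $f$ as a tempered distribution on $\mathbb C=\mathbb R^2$. By homogeneity and rotation equivariance, its Fourier transform equals $C|\varsigma|^{-p-3}\varsigma$ for $\varsigma\neq0$. If $C=0$, then $f$ would be a polynomial. This is false because $p$ is not an odd integer.

Hence $\widehat{f\circ\mathsf D}$ is smooth and nonvanishing away from the origin, and homogeneous of degree $-p-2$. Multiplying $f\circ\mathsf D$ by $\chi_0$ changes this transform by a function that decays rapidly at infinity. Since $n/K\ge M^\delta$ and $k_n/n\to0$, scaling gives, uniformly for $M<n\le2M$,
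$$\int_0^\infty S_n\cos(k_nx)\,dx=C'e^{-in\theta_0}n^{-p-2}\big(\cos(k_nx_0)+o(1)\big),\qquad C'\ne0 .$$
Together with (5.2) and (5.4), this yields $\sum_{M<n\le2M}\cos^2(k_nx_0)=o(M)$. But comparison with an integral shows that this sum is $M/2+O(\sqrt M)$. This is a contradiction. ∎

## 6. The Fermi golden rule at every order

Let $\sigma$ denote the parameter $a\in(1,2)$ or $\tau\in(0,1)$, so now $p\ge3$. Fix $N\ge2$ and put
$$I_N=\{\sigma:(N-1)\lambda<1\}.$$
By Lemma 2.1, $I_N$ is an open interval ending at the critical endpoint. We do not require $N\lambda>1$.

Let $\psi=Q+\sum_{n\ge1}\alpha_nz^n$ and $\psi^\sharp=Q+\sum_{n\ge1}\beta_nz^n$ be formal series, and let $\mathcal D=z\partial_z$. Consider
$$\lambda\mathcal D\psi+\psi''-\psi+g(\psi\psi^\sharp)\psi=0,\qquad-\lambda\mathcal D\psi^\sharp+(\psi^\sharp)''-\psi^\sharp+g(\psi\psi^\sharp)\psi^\sharp=0 .\tag{6.1}$$
At order one this is solved by $\mathbf a_1$. At order $n\ge2$ it reads $L(n\lambda)\mathbf a_n=\mathbf F_n$, where $\mathbf a_n=(\alpha_n,\beta_n)$ and $\mathbf F_n$ depends only on $\mathbf a_1,\dots,\mathbf a_{n-1}$. It has a unique $L^2$ solution whenever $n\lambda<1$.

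The $j$-th derivatives of $f$ at $Q$ are $O(Q^{p-j})$. The operator $L(n\lambda)^{-1}$ preserves exponential decay rates below $\sqrt{1-n\lambda}$. So induction gives, for $\lambda<\ell<1/(N-1)$,
$$|\mathbf a_n|\lesssim Qe^{n\ell|x|}\quad(n<N),\qquad|\mathbf F_n|\lesssim Q^pe^{n\ell|x|}\quad(n\le N).\tag{6.2}$$
Since $N\ell<2$, we have $\mathbf F_N\in L^2_1$. Lemma 2.3 with $\gamma=1$ lets us define, on all of $I_N$,
$$\Gamma_N=\int\mathbf F_N\cdot\Psi_{N\lambda}.$$
Its zeros do not depend on the normalizations of $\mathbf a_1$ and $\Psi$. Choose these analytically near a given $\sigma$. All the exponential rates above have room to spare, so the construction is analytic in $\sigma$ in fixed weighted spaces. Thus $\Gamma_N$ is real analytic on $I_N$, including at the point where $N\lambda=1$.

**Lemma 6.1.** *If $(N-1)\lambda<1<N\lambda$, then $b_N(\omega,r)=(\Gamma_N+o(1))r^N$ as $(\omega,r)\to(1,0)$.*

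*Proof.* Solve (3.3) formally in powers of $r$, at fixed $(\omega,\Lambda)$. Thus $v^{(1)}=V$, $F^{(j)}$ is the coefficient of $r^j$ in $\mathcal N(\sum_{i<j}r^iv^{(i)})$, and $v^{(j)}$ is the first component of $\mathcal SF^{(j)}$.

These are trigonometric polynomials in $\theta$ of degree at most $j$. The bounds (6.2) hold for them with $Q_\omega$ in place of $Q$. At $(\omega,\Lambda)=(1,\lambda)$, the harmonics $\pm N$ of $F^{(N)}$ form the vector $\mathbf F_N$.

Let $v^{\rm app}=\sum_{j<N}r^jv^{(j)}$ and $t=re^{\ell|x|}$. We claim that
$$\Big|\mathcal N(v^{\rm app})-\sum_{j=2}^Nr^jF^{(j)}\Big|\lesssim Q_\omega^p\big(t^{N+1}+t^{p(N-1)}\big).$$
Where $t$ is small, $|v^{\rm app}|\le Q_\omega/2$ and this is Taylor's formula. Elsewhere, estimate each term separately, using $|Q_\omega+v^{\rm app}|\lesssim Q_\omega t^{N-1}$.

Since $p(N-1)\ge N+1$ and $(N-1)\ell<1-2c$, the right side is $O(r^{N+1})$ in $\mathcal Y^0$. Let $v=\phi-Q_\omega$. Then $\|\mathcal N(v)-\mathcal N(v^{\rm app})\|_{\mathcal Y^0}\lesssim r\|v-v^{\rm app}\|_{\mathcal Y^0}$. So (3.3) gives $v-v^{\rm app}=O(r^N)$, and hence
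$$\mathcal N(v)=\sum_{j=2}^Nr^jF^{(j)}+O(r^{N+1})\quad\text{in }\mathcal Y^0.$$
Now apply (3.2) and continuity in $(\omega,\Lambda)$. ∎

**Lemma 6.2.** *For every $N\ge2$, $\Gamma_N\neq0$ near the critical endpoint.*

*Proof.* Near the endpoint $N\lambda<1$, so (6.1) can be solved through order $N$. We work modulo $z^{N+1}$. We will show that, suitably normalized, $(\psi,\psi^\sharp)$ approaches $(e^zQ,e^{-z}Q)$ as $\lambda\to0$.

Define a scalar series $\Theta$, without constant term, by $e^{2\Theta}=\int\psi Q\big/\int\psi^\sharp Q$. Put $\Omega=1-\lambda\mathcal D\Theta$, and define series $P,s,\rho$ by
$$\psi=e^\Theta(P+\lambda s),\qquad\psi^\sharp=e^{-\Theta}(P-\lambda s),\qquad P=Q_\Omega+\lambda^2\rho .$$
Then $\int sQ=0$. With $g=g(P^2-\lambda^2s^2)$, the system (6.1) and its consequence $\mathcal D\int\psi\psi^\sharp=0$ become
$$\lambda^2\mathcal Ds+P''-\Omega P+gP=0,\qquad\mathcal DP+s''-\Omega s+gs=0,\qquad\int(P^2-\lambda^2s^2)=M(1).$$
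Subtract the equation of $Q_\Omega$ from the first, and divide the first and third by $\lambda^2$. At order $n$,
$$\begin{aligned}ns_n-L_+\rho_n&=e_1,\\ n(\Omega_n\partial_\omega Q+\lambda^2\rho_n)-L_-s_n&=e_2,\\ \lambda^{-2}M'(1)\,\Omega_n+2\textstyle\int Q\rho_n&=e_3.\end{aligned}\tag{6.3}$$
The $e_i$ vanish for $n=1$. In general they are polynomials in $\lambda^2$ and in $(\Omega_j,\rho_j,s_j)_{j<n}$. The only negative powers of $\lambda$ occur in $e_3$, through the coefficients $\lambda^{-2}M^{(k)}(1)$.

Use the norm $\sup_xe^{(1-1/(2N))|x|}|\cdot|$ on even functions. Let $\Pi$ be the orthogonal projection onto $Q^\perp$. The operators $L_+^{-1}$ and $L_-^{-1}\Pi$ are uniformly bounded up to the critical endpoint, since the kernels of $L_\pm$ do not change there.

Suppose the $e_i$ are $O(1)$. The first two equations of (6.3) give $s_n,\rho_n=O(1+|\Omega_n|)$ and
$$s_n=n\Omega_nL_-^{-1}\Pi\partial_\omega Q+O(1+\lambda^2|\Omega_n|).$$
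Since $L_+\partial_\omega Q=-Q$, we have $\int Q\rho_n=-n\int s_n\partial_\omega Q+O(1)$. The third equation becomes
$$\big(\lambda^{-2}M'(1)-2n^2k_0+O(\lambda^2)\big)\Omega_n=O(1),\qquad k_0=\langle L_-^{-1}\Pi\partial_\omega Q,\Pi\partial_\omega Q\rangle.\tag{6.4}$$
The number $k_0$ has a positive limit, because $\partial_\omega Q$ is not a multiple of $Q$.

For $n=1$ the right side of (6.4) is zero. Also $\Omega_1\ne0$, since otherwise $s_1=\rho_1=0$ and $\mathbf a_1=0$. Hence $\lambda^{-2}M'(1)=2k_0+O(\lambda^2)$. By (2.1), all the numbers $\lambda^{-2}M^{(k)}(1)$, $1\le k\le N$, are bounded.

Normalize $\mathbf a_1$ by $\Omega_1=-1$. For $n\ge2$, the coefficient in (6.4) is $2k_0(1-n^2)+O(\lambda^2)$, which stays away from zero. By induction, $\Omega_n,\rho_n,s_n=O(1)$ for all $n\le N$.

Now replace $z$ by $\lambda z$, which only renormalizes $\mathbf a_1$. Coefficientwise, $\Theta=z+O(\lambda)$ and $P\pm\lambda s=Q+O(\lambda)$. The first equation of (6.1) at order $N$ is therefore
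$$-\alpha_N''+(1-N\lambda)\alpha_N=\frac{f(Q)}{N!}+O\big(\lambda e^{-2|x|}\big).$$
If $\Gamma_N=0$, then Lemma 2.3 and uniqueness in $L^2$ give $\mathbf a_N\in H^2_1$. The left side then integrates to zero against $\cosh(\sqrt{1-N\lambda}\,x)$. The right side integrates to at least $\frac1{N!}\int f(Q)-O(\lambda)$, which is positive for small $\lambda$. ∎

**Lemma 6.3.** *For $N\ge3$, $\Gamma_N$ has finitely many zeros in $I_N$. The zeros of $\Gamma_2$ can accumulate only at the cubic endpoint.*

*Proof.* By analyticity and Lemma 6.2, zeros can accumulate only at the endpoint $\sigma_0$ where $(N-1)\lambda=1$.

Let $N\ge3$ and write $\sigma=\sigma_0\pm t^2$, choosing the sign that enters $I_N$. Then $\kappa=\sqrt{1-(N-1)\lambda}$ extends analytically in $t$ through $0$. So do $\mathbf a_1,\dots,\mathbf a_{N-2}$, $\mathbf F_{N-1}$ and $\Psi_{N\lambda}$. With $\kappa'=\sqrt{2-\kappa^2}$,
$$\mathbf a_{N-1}=(1-\mathcal K\mathcal U)^{-1}\mathcal K\mathbf F_{N-1},\qquad\mathcal K=\operatorname{diag}\Big(\frac{e^{-\kappa|x|}}{2\kappa},\frac{e^{-\kappa'|x|}}{2\kappa'}\Big)*.$$
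On $L^2_{-\gamma}$ with $\gamma>0$ small, $\mathcal K\mathcal U$ is compact and meromorphic in $t$, with principal part of finite rank. For small $t>0$, the operator $1-\mathcal K\mathcal U$ is invertible by Lemma 2.1. The meromorphic Fredholm theorem shows that $\mathbf a_{N-1}$ is meromorphic at $t=0$.

The vector $\mathbf F_N$ is affine in $\mathbf a_{N-1}$, with coefficient $O(e^{-(2-\ell)|x|})$, where $\ell$ is close to $\lambda(\sigma_0)\le1/2$. So $\mathbf F_N$ is meromorphic with values in $L^2_1$, and $\Gamma_N$ is meromorphic at $t=0$. It is not identically zero, so its zeros do not accumulate there. ∎

## 7. Proofs of Theorems 1 and 2

**Theorem 1.** For $n\ge2$, let $p_n\in(3,5)$ be the unique exponent with $\lambda(p_n)=1/n$. By Lemma 2.1, $p_n$ increases to $5$, $p_2>3+\sqrt3$, and $\lambda>1/2$ on $(2,p_2)\setminus\{3\}$. Propositions 5.1 and 4.1 give asymptotic stability on that whole set.

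For $N\ge3$ and $p\in(p_{N-1},p_N)$, Lemma 6.1 and Proposition 4.1 give asymptotic stability unless $\Gamma_N=0$. By Lemma 6.3, this excludes finitely many points of each interval. These points, together with the $p_n$, form the sequence $(\pi_j)$. ∎

**Theorem 2.** By Lemma 2.1, $\lambda$ decreases from $1$ to $0$ as $\omega$ increases from $0$ to $\infty$.

For all sufficiently small $\omega$, [M, Theorem 1] states that every even solution starting near $Q_\omega$ converges locally, up to a phase, to a ground state. As in the proof of Theorem 3, this excludes even breathers near $Q_\omega$. So $B>0$ for small $r>0$, and Proposition 4.1 gives asymptotic stability without symmetry.

Among the remaining frequencies, exclude those with $1/\lambda\in\mathbb N$, and the zeros of $\Gamma_N$ in each interval $\{1/N<\lambda<1/(N-1)\}$. By Lemma 6.3, these form an increasing sequence tending to infinity. At every other frequency, Lemma 6.1 and Proposition 4.1 apply. ∎
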